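\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\df}{\mathsf{def}}
\newcommand{\Cu}{\mathrm{Cu}}

\title{Every hereditary property of Boolean functions\\ is tolerantly testable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Call a property of Boolean functions \emph{hereditary} if it is preserved when variables are permuted, negated, identified with one another, or fixed to constants. Juntas, halfspaces, polynomial threshold functions and low-degree polynomials over finite fields all define such properties. We show that for every hereditary property and every $\eps>0$, a number of non-adaptive queries independent of the dimension suffices
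\begin{enumerate}
\item to estimate the distance from $f:\{0,1\}^n\to\{0,1\}$ to the property within $\eps$, and
\item to test the property with one-sided error.
\end{enumerate}
No smoothness or algebraic structure is assumed. The algorithm hashes the variables into a constant number of buckets and computes the distance for the resulting function. As a consequence we characterize the properties that have oblivious one-sided testers. These are the analogues for Boolean functions of the theorems of Alon and Shapira and of Fischer and Newman on hereditary graph properties. The proof shows that everything such an algorithm can see is generated by low-degree real polynomials and maps into compact nilspaces.
\end{abstract}

\section{Introduction}

De, Mossel and Neeman~\cite{DMN} showed that the distance from a function on Gaussian space to the smooth linear $k$-juntas can be estimated with a number of queries independent of the dimension. Their theorem belongs to a long list of dimension-free testers, each tailored to the structure of its class. We show that on the Boolean cube one closure property is enough to guarantee such a tester.

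\subsection{Tolerant Testing of Boolean Functions}

Write $Q_n=\{0,1\}^n$. A \emph{property} $\C$ consists of a set $\C_n$ of functions $Q_n\to\{0,1\}$ for each $n$. Under the uniform distribution, put $\dist(f,g)=\Pr[f(x)\ne g(x)]$ and $\dist(f,\C)=\min_{g\in\C_n}\dist(f,g)$, with the value $1$ if $\C_n$ is empty. A \emph{tester} distinguishes $f\in\C$ from $\dist(f,\C)\ge\eps$ with probability $2/3$. It is \emph{one-sided} if it never rejects a member of $\C$. A \emph{fully tolerant} tester~\cite{PRR} distinguishes $\dist(f,\C)\le c_\ell$ from $\dist(f,\C)\ge c_u$ for any given $c_\ell<c_u$. This amounts to estimating the distance.

The known dimension-free testers come mostly from three separate theories. Classes that are well approximated by juntas are tested by isolating influential variables~\cite{FKRSS,DLM}. Halfspaces and linear juntas are tested using Gaussian geometry~\cite{MORS,DMN}. Algebraic properties are tested using invariance under the affine group and higher-order Fourier analysis~\cite{BFHHL,HL,TZ}. None of these methods applies to a class that mixes, say, threshold gates with modular gates.

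\subsection{Hereditary Properties}

For dense graphs there is a general explanation of testability. Alon and Shapira~\cite{AS} proved that every property closed under taking induced subgraphs has a one-sided tester, and that these are essentially the only properties with oblivious one-sided testers. Fischer and Newman~\cite{FN} proved that the distance to such a property can also be estimated. Finding a comparable theory for Boolean functions, without assuming linear invariance, is a well-known problem; see~\cite{BWY}. We use the following notion of substructure.

\begin{definition}
A \emph{projection} is a map $M:Q_m\to Q_n$ in which each coordinate of $M(a)$ is one of the $2m+2$ functions $0$, $1$, $a_j$, $1-a_j$. In a \emph{random projection} these $n$ choices are independent and uniform. A property $\C$ is \emph{hereditary} if $g\circ M\in\C$ for every $g\in\C$ and every injective projection $M$.
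\end{definition}

\subsection{Our Results: tolerant testers for all hereditary properties}

Our main theorem says that a random projection of constant size preserves the distance to a hereditary property.

\begin{theorem}\label{thm:main}
For every hereditary property $\C$ and every $\eps>0$ there is an $m_0$ with the following guarantee. If $m\ge m_0$, $n\ge m^2$, $f:Q_n\to\{0,1\}$, and $M:Q_m\to Q_n$ is a random projection, then
\[
\Pr\big[\,|\dist(f\circ M,\C)-\dist(f,\C)|>\eps\,\big]\le\eps .
\]
\end{theorem}

\begin{corollary}\label{cor:test}
Every hereditary property has a fully tolerant tester and a one-sided tester. Both are non-adaptive, and their query complexity is independent of $n$.
\end{corollary}

Here are some properties to which this applies.
\begin{itemize}
\item For any family $\mathcal G$ of functions $\R^k\to\{0,1\}$, the functions $x\mapsto g(Wx+b)$ with $g\in\mathcal G$ and $W,b$ arbitrary. This is a counterpart on the cube of the induced classes of~\cite{DMN}, and it needs no bound on surface area.
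\item Halfspaces, degree-$d$ polynomial threshold functions, and Boolean functions of $k$ of these.
\item Circuits with at most $k$ threshold and modular gates, with arbitrary fan-in, weights and moduli.
\item Affine-invariant properties over $\mathbb F_2$ that are closed under restriction to affine subspaces. Here we recover the corresponding cases of~\cite{BFHHL,HL,TZ}.
\item Arbitrary unions and intersections of hereditary properties.
\end{itemize}
Neither negation nor identification can be dropped from the definition. Monotonicity is preserved by all the other operations but not by negation, and unateness by all the others but not by identification. Both need $n^{\Omega(1)}$ queries~\cite{BB,CWX}.

There is also a converse. Call a tester \emph{oblivious} if it chooses $m=m(\eps)$, samples a uniformly random injective projection $M$, and decides from $f\circ M$ alone. It need only be correct for large $n$. Call $\mathcal P$ \emph{semi-hereditary} if some hereditary $\C\supseteq\mathcal P$ satisfies $\max_{f\in\C_n}\dist(f,\mathcal P)\to0$.

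\begin{theorem}\label{thm:char}
A property has an oblivious one-sided tester if and only if it is semi-hereditary.
\end{theorem}

The proofs use compactness and give no explicit bound on $m_0$. They concern the cube, and do not improve the quantitative Gaussian bounds of~\cite{DMN}.

\subsection{Techniques}

The difficult half of Theorem~\ref{thm:main} is that $f\circ M$ cannot be much closer to $\C$ than $f$ is. Suppose that it is, along a sequence of examples $f_\nu$, with witnesses $g_\nu\in\C$. We will find a highly atypical projection of a much later witness $g_{\nu'}$ that is close to $f_\nu$. There are three steps.
\begin{enumerate}
\item[I.] In an ultraproduct of cubes we define $\sigma$-algebras $\Z_0\subseteq\Z_1\subseteq\cdots$ which contain all the structure that random projections can detect. The first consists of the noise-stable functions. It is generated by single coordinates and by polynomials that behave like independent Gaussians.
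\item[II.] We prove an inverse theorem: $\Z_k$ is generated by $\Z_0$ and by maps into $k$-step nilspaces that preserve cubes \emph{exactly}. The cube offers no way to translate a configuration without disturbing the variables it uses. We therefore reserve some coordinates for translations, apply a structure theorem of Candela and Szegedy to the others at a very small scale, and pass to the global scale by an agreement argument.
\item[III.] We condition a random projection of $g_{\nu'}$, one level at a time, so that its features match those of $f_\nu$. At level $k$ the discrepancy is nearly a polynomial of degree $k$. Adding such a polynomial is a symmetry of the random projection, so the discrepancy can be removed.
\end{enumerate}

\paragraph{Related work:} The use of limits follows Lov\'asz and Szegedy~\cite{LS} and Elek and Szegedy~\cite{ES}. The $\sigma$-algebras $\Z_k$ are modeled on the factors of Host and Kra~\cite{HK}. The description of $\Z_0$ is a limiting form of the decomposition and central limit theorem of De and Servedio~\cite{DS}; see also~\cite{Kane,NP,HMP,Jones}. We include a proof of the version we need. For $k=1$, step II is a qualitative relative of the inverse theorems of Bhangale, Khot, Liu and Minzer~\cite{BKLM}, and our agreement argument draws on their use of small-set expansion and on~\cite{DFH}. The averaging in Lemma~\ref{lem:reserved} adapts the treatment of cubic exchangeability in~\cite{CS}, and Lemma~\ref{lem:nilglobal} follows the level-by-level stability argument of~\cite{CS2}. Appendix~\ref{app:poly} extends the induction of~\cite{BKSSZ,BSS} from exact to approximate identities.

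\section{Preliminaries}

\subsection{Ultraproducts and random cubes}

Fix a non-principal ultrafilter. All limits in $\nu$ are taken along it. Given $n_\nu\to\infty$, let $\Omega$ be the ultraproduct of the $Q_{n_\nu}$ with its Loeb measure (see~\cite{ES}). An object given by a sequence indexed by $\nu$ is \emph{internal}. An internal map into a compact metric space is identified with its pointwise limit, and every measurable map into such a space agrees almost everywhere with an internal one. We use the same conventions, and Fubini's theorem for Loeb measures, when there is additional randomness. All $\sigma$-algebras are taken modulo null sets, and $h\in\Z$ means that $h$ is $\Z$-measurable.

A random set of \emph{density} $\beta$ contains each coordinate independently with probability $\beta$. The \emph{subcube} $(A,z)$ consists of the points that agree with $z$ outside $A$. It is a \emph{random subcube of density $\beta$} if $A$ is such a set and $z$ is uniform. Almost surely it is again an ultraproduct of cubes.

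Let $\delta_1,\dots,\delta_m>0$ and $\delta_0=1-\sum_j\delta_j>0$. Put each coordinate independently into the block $B_j$ with probability $\delta_j$, and let $x$ be uniform. For $a\in Q_m$, obtain $x^a$ by flipping the blocks $B_j$ with $a_j=1$. We call $(x^a)_a$ a \emph{$\delta$-cube} of dimension $m$. Its law is invariant under the reflections $a\mapsto a\oplus b$. A random projection is the case $\delta_j=1/(m+1)$. For a group-valued function we write $\Delta\psi=\sum_a(-1)^{|a|}\psi(x^a)$.

Let $N_\rho$ be the noise operator. We use hypercontractivity~\cite{OD} in two forms: $\langle v,N_\rho v\rangle\le\|v\|_{1+\rho}^2$, and the equivalence of all $L^p$ norms on real polynomials of bounded degree. For bounded real functions $f_a$, put $\Lambda_\delta(f)=\E\prod_af_a(x^a)$. If only $\delta_j$ and $\delta_0$ vary, then
\begin{equation}\label{eq:face}
\Lambda_\delta(f)=\langle G,N_\rho G'\rangle,\qquad \rho=1-2\delta_j/(\delta_0+\delta_j).
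\end{equation}
Here $G,G'$ are the products over the two faces $a_j=0,1$, viewed as functions of $x$ and the other blocks, and $N_\rho$ acts outside those blocks.

\begin{fact}[Witsenhausen~\cite{Wit}]\label{fact:wit}
If the pairs $(u_i,v_i)$ are i.i.d.\ with maximal correlation $\rho$, then $|\mathrm{Cov}(F(u),G(v))|\le\rho\|F\|_2\|G\|_2$ for all $F,G$.
\end{fact}

We apply this when the law of $(u_i,v_i)$ tends to a product law on a finite set under which $u_i$ has full support. In that case $\rho\to0$.

\subsection{The $\sigma$-algebras $\Z_k$}

Let $A=(A_1,\dots,A_{k+1})$ be disjoint random blocks of density $\delta$ each. Let $\B_\delta$ be generated by those internal functions of $(A,x)$ which, for some $i$, do not depend on $x|_{A_i}$.

\begin{definition}
A function $g\in L^2(\Omega)$ has \emph{order $k$} if $\|g-\E[g\mid\B_\delta]\|_2\to0$ as $\delta\to0$.
\end{definition}

These functions form a closed subspace that contains the constants and is closed under conjugation and absolute values. Hence they form $L^2(\Z_k)$ for a $\sigma$-algebra $\Z_k$, and $\Z_k\subseteq\Z_{k+1}$. Let $H_d\subseteq L^2(\Omega)$ be the space of internal real polynomials of bounded norm whose Fourier support lies in level $d$. Fourier expansion shows that the real functions in $L^2(\Z_0)$ form $\bigoplus_dH_d$, and that $N_\rho\to\E[\,\cdot\mid\Z_0]$ strongly as $\rho\uparrow1$.

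Let $y$ be an independent copy of $x$, and let $x^a$ equal $y$ on the blocks $A_i$ with $a_i=1$ and equal $x$ elsewhere. This is a cube with all weights $\delta/2$. The \emph{box norm} is defined by $\|h\|_\delta^{2^{k+1}}=\E\prod_{a\in Q_{k+1}}h(x^a)$, with a conjugate when $|a|$ is odd. Applying Cauchy--Schwarz once for each block shows that $\|h\|_\delta$ bounds the correlation of $h$ with any product of $k+1$ functions, bounded by $1$, of which the $i$th ignores $x|_{A_i}$.

\begin{lemma}\label{lem:box}
Let $h$ be bounded. If $h\perp\Z_k$, then $\|h\|_\delta=0$ and $\E[h\mid\B_\delta]=0$ for all $\delta$. Conversely, if $\|h\|_\delta=0$ along a sequence $\delta\to0$, then $h\perp\Z_k$.
\end{lemma}
\begin{proof}
By Cauchy--Schwarz as above, $\|h\|_\delta=0$ implies $\E[h\mid\B_\delta]=0$. This gives the converse. For the first claim, fix $\delta'$ and write $\|h\|_{\delta'}^{2^{k+1}}=\E[hD]$, where $D(x)$ is the conditional expectation, given $x$, of the product over $a\ne0$. It suffices to show that $D\in\Z_k$.

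Thin the blocks at random to blocks $A_i$ of density $\delta$. Let $D_\delta$ be the conditional expectation of the same product given $(x,A)$. Each factor with $a_i=1$ ignores $x|_{A_i}$. Approximating the expectation by an empirical mean therefore gives $D_\delta\in\B_\delta$. By Fact~\ref{fact:wit}, $\|D_\delta-D\|_2\to0$.
\end{proof}

\begin{lemma}\label{lem:restrict}
Let $g\in\Z_k$ and $h\perp\Z_k$ be bounded. Almost surely, their restrictions to a random subcube have the same two properties on that subcube.
\end{lemma}
\begin{proof}
The expected $2^{k+1}$-th power of a box norm of the restricted $h$ is the same power of a box norm of $h$, so it vanishes. Likewise, the expected squared distance from the restricted $g$ to $L^2(\B_\delta)$ tends to $0$. It does so almost surely along a subsequence. By Lemma~\ref{lem:box}, the restricted $g$ is then orthogonal to every bounded function that is orthogonal to $\Z_k$.
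\end{proof}

We identify vertices of $Q_m$ with subsets of $[m]$.

\begin{lemma}\label{lem:vn}
Consider a cube of dimension $m$ with any weights, and a vertex $a$ with $|a|\le k+1$. Let $h$ and $g_b$ be bounded, with $h\perp\Z_k$ and with $g_b\in\Z_k$ for all $b\supseteq a$. Then $\E\big[h(x^a)\prod_{b\in Q_m}g_b(x^b)\big]=0$.
\end{lemma}
\begin{proof}
Choose blocks $A_1,\dots,A_{k+1}$ of small density $\delta$, and independent uniform points $y,y'$. If $a\neq\emptyset$, fix a surjection $j:[k+1]\to a$. On $A_i$, let $x^b$ equal $y$ if $j(i)\in b$, and $y'$ otherwise. If $a=\emptyset$, let $x^b=y$ on every $A_i$. For small $\delta$, the other coordinates can be sampled so that the cube has the required weights.

If $b\not\supseteq a$, then $x^b$ ignores $y|_{A_i}$ for some $i$. If $b\supseteq a$, then $x^b$ is uniform, is independent of $A$, and equals $y$ on all the blocks. So $g_b(x^b)$ is within $o(1)$ in $L^2$ of a $\B_\delta$-measurable function of $(A,x^b)$. Hence, up to $o(1)$, $\prod_bg_b(x^b)$ lies in the closed span of products of functions that each ignore some $y|_{A_i}$. These are uncorrelated with $h(x^a)$ because $\|h\|_\delta=0$. Let $\delta\to0$.
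\end{proof}

\subsection{Local laws}

\begin{lemma}\label{lem:limit}
Let $J$ be a set of directions, and fix the weights of the directions outside $J$. Then $\Lambda_\delta(f)$ has a limit as $(\delta_j)_{j\in J}\to0$ jointly. If all the $f_a$ are equal, it increases to this limit.
\end{lemma}
\begin{proof}
Let $\sigma$ range over the maps of $Q_m$ that apply a function $\{0,1\}\to\{0,1\}$ to each coordinate in $J$. Put $(f\circ\sigma)_a=f_{\sigma(a)}$ and $S_\delta=\sum_\sigma\Lambda_\delta(f\circ\sigma)$. For each $j\in J$, summing \eqref{eq:face} over the four choices of $\sigma_j$ expresses $S_\delta$ as a sum of terms $\langle G_0+G_1,N_\rho(G_0+G_1)\rangle$. So, for small weights, $S_\delta$ increases when any $\delta_j$ decreases. Being bounded, it has a joint limit.

Now induct on the number of directions in $J$ on which $a\mapsto f_a$ depends. If $\sigma$ is bijective in all these directions, its term equals $\Lambda_\delta(f)$ by reflection invariance. Every other term converges by induction.
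\end{proof}

Let $\Xi:\Omega\to\X$ be a measurable map into a compact metric space. By the lemma, there is a $\Z_0$-measurable random sequence $s=(\mu_s^m)_{m\ge0}$ of probability measures on the spaces $\X^{Q_m}$ such that
\[
\lim_{\delta\to0}\E\big[w(x)F\big((\Xi(x^a))_a\big)\big]=\E\Big[w\int F\,d\mu^m_s\Big]
\]
for bounded $w\in\Z_0$ and continuous $F$. We call $s$ the \emph{local law} of $\Xi$. Its first term $\mu_s^0$ is the conditional law of $\Xi$ given $\Z_0$. Note that $w(x^a)-w(x)\to0$ in $L^2$, and that every vertex is uniform. So, by approximation, the identity persists when $F$ is a continuous function of bounded Borel functions of the individual pairs $(s,\Xi)(x^a)$.

\begin{definition}[\cite{CS}]
A sequence of probability measures $\mu^m$ on $\X^{Q_m}$ is a \emph{cubic coupling} if:
\begin{enumerate}
\item composition with any injective projection $Q_l\to Q_m$ takes $\mu^m$ to $\mu^l$;
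\item $\mu^1=\mu^0\times\mu^0$;
\item under $\mu^m$, the faces $\{a_m=0\}$ and $\{a_{m-1}=0\}$ are conditionally independent given their intersection.
\end{enumerate}
\end{definition}

A local law almost surely satisfies (1), by Lemma~\ref{lem:limit}. It satisfies (2) because $N_\rho\to\E[\,\cdot\mid\Z_0]$.

\subsection{Useful results about nilspaces and polynomials}

For an abelian group $T$, a \emph{polynomial of degree at most $k$} is a map $Q_n\to T$ of the form $\sum_{|e|\le k}c_e\prod_{i\in e}x_i$ with $c_e\in T$. Equivalently, its alternating sum vanishes along every projection of dimension $k+1$.

A \emph{compact $k$-step nilspace} is a compact metric space $X$ with closed sets of \emph{cubes} $\Cu^n(X)\subseteq X^{Q_n}$ satisfying three conditions. Cubes are closed under composition with projections, and $\Cu^1(X)=X^2$. A map on $Q_n\setminus\{1^n\}$ whose faces through $0^n$ are cubes extends to a cube. This extension is unique when $n=k+1$. In particular, any vertex of a $(k+1)$-cube is a continuous function of the others. A $0$-step nilspace is a point, and a countable product of compact $k$-step nilspaces is again one. We quote two theorems.

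\begin{theorem}[Antol\'in Camarena and Szegedy~\cite{ACS}; see~\cite{Can}]\label{thm:nil}
Let $X$ be a compact $k$-step nilspace with $k\ge1$. A compact abelian group $T$ acts freely and continuously on $X$, with quotient $\pi:X\to\bar X$ a compact $(k-1)$-step nilspace. The map $\pi$ takes $\Cu^n(X)$ onto $\Cu^n(\bar X)$. The cubes lying over a given cube form one coset of the $T$-valued polynomials of degree at most $k$.

Moreover, $X$ is an inverse limit of $k$-step nilspaces of \emph{finite rank}, meaning that the groups at all levels are Lie groups.
\end{theorem}

\begin{theorem}[Candela and Szegedy~{\cite[\S\S3--4]{CS}}]\label{thm:cs}
Let $(\mu^m)$ be a cubic coupling on $\X$. Let $\mathcal F_k$ be the $\sigma$-algebra on $\X$ generated by the functions $\E_{\mu^{k+1}}[\prod_{a\ne0}F_a(\xi_a)\mid\xi_0]$ with $F_a$ bounded. There are a compact $k$-step nilspace $X$ and a measurable map $\gamma:\X\to X$ that generates $\mathcal F_k$ modulo null sets, such that $(\gamma(\xi_a))_a\in\Cu^m(X)$ holds $\mu^m$-almost surely for every $m$.
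\end{theorem}

We embed a compact abelian Lie group in $(\R/\mathbb Z)^r$ as a product of circles and cyclic groups, and write $|t|$ for the Euclidean distance to $0$. The next two lemmas are proved in Appendix~\ref{app:poly}.

\begin{lemma}\label{lem:small}
There is a $c_k>0$ such that every polynomial $p:Q_n\to\R/\mathbb Z$ of degree at most $k$ with $\E|p|\le c_k$ is the reduction of a real polynomial $\tilde p$ of degree at most $k$ with $\|\tilde p\|_2\le2\cdot3^k\,\E|p|$. In particular, the degree-$k$ coefficients of $p$ have $\ell^2$ norm $O_k(\E|p|)$.
\end{lemma}

\begin{lemma}\label{lem:stable}
Let $T$ be a compact abelian Lie group and $\psi:Q_n\to T$. There is a polynomial $p$ of degree at most $k$ with $\E|\psi-p|^2\le O_{k,T}(\E|\Delta\psi|^2)$, where $\Delta$ is taken on the $(k+1)$-dimensional cube with all weights $1/(2k+2)$.
\end{lemma}

Passing to Lie quotients with small kernels, and lifting coefficients, gives a version for every compact metrizable abelian group. Namely, if $\Delta\psi_\nu\to0$ in probability, then $\psi_\nu-p_\nu\to0$ in probability for some polynomials $p_\nu$ of degree at most $k$.

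\subsection{Frames}

Put $\chi_i=(-1)^{x_i}$. Write $u\in H_d$ as $\sum\tau(i_1,\dots,i_d)\chi_{i_1}\cdots\chi_{i_d}$, where $\tau$ is symmetric and vanishes when two indices agree. For $d=1$, call $u$ \emph{regular} if $\max_i|\tau(i)|\to0$. For $d\ge2$, call it regular if every $n^l\times n^{d-l}$ flattening of $\tau$, with $0<l<d$, has operator norm tending to $0$. A \emph{bit} is an element $\pm\chi_{i_\nu}$. A \emph{frame} is a countable orthonormal family of bits and regular elements. The following is proved in Appendix~\ref{app:frames}.

\begin{lemma}\label{lem:frames}
\begin{enumerate}
\item[(a)] Any frame can be extended so that it generates any given countable family of $\Z_0$-measurable functions.
\item[(b)] On a $\delta$-cube, the members of a frame give independent arrays. A bit has the law of one coordinate of the cube. A regular element of $H_d$ is a centered Gaussian array with covariance $\rho(a,b)^d$, where $\rho(a,b)=\E[\chi_1(x^a)\chi_1(x^b)]$.
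\item[(c)] Suppose that internal polynomials of bounded degree, possibly on another ultraproduct, have the same joint law as a frame on all cubes with rational weights. Then they form a frame with the same degrees and the same set of bits.
\end{enumerate}
\end{lemma}

\section{Functions of bounded order and maps into nilspaces}

A \emph{$k$-step nil-map} on $\Omega$ is an internal map $P$ with $P_\nu\in\Cu^{n_\nu}(X)$, for a fixed compact $k$-step nilspace $X$. Let $\N_k$ be the $\sigma$-algebra generated by $\Z_0$ and all $k$-step nil-maps. This section proves the following inverse theorem.

\begin{theorem}\label{thm:inverse}
$\Z_k=\N_k$ for every $k$.
\end{theorem}

One inclusion is immediate. The value $P(x)$ is a continuous function of the values at the points obtained by setting a nonempty union of the blocks $A_1,\dots,A_{k+1}$ to zero. So $P\in\B_\delta$ for all $\delta$.

\subsection{From local to global structure}

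For a map $\psi$ into a compact abelian Lie group, put $\df_k(\psi)=\int|\Delta|^2d\mu_s^{k+1}$, where $s$ is the local law of $\psi$. This is a $\Z_0$-measurable function.

\begin{lemma}\label{lem:global}
For every compact abelian Lie group $T$, every $k\ge0$ and every $\eps>0$, there is an $\eta>0$ as follows. If $\psi:\Omega\to T$ has $\df_k(\psi)\le\eta$ on a set $U\in\Z_0$ of positive measure, then some internal polynomial $p$ of degree at most $k$ satisfies $\E[|\psi-p|\mid\Z_0]\le\eps$ on a subset of $U$ of positive measure.
\end{lemma}
\begin{proof}
For $k=0$, two independent samples from $\mu_s^0$ are close on average, so a constant from a finite net works. For $k\ge1$, by induction it suffices to find $p$ with $\df_{k-1}(\psi-p)=O(\eta)$ on a subset of $U$ of positive measure. Implied constants depend only on $T$ and $k$. We take $\psi$ and $U$ internal.

\emph{Step 1: local polynomials.} Let $p_{A,z}$ be a polynomial of degree at most $k$ that is nearest to $\psi$ in $L^2$ on the subcube $(A,z)$. Let $\tau(A,z)$ be its vector of degree-$k$ coefficients. Take independent sets $A,A'$ of small density $\delta$ and a uniform $z$, and obtain $z'$ by resampling $z$ on $A'$.

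The subcubes $(A,z)$, $(A',z)$ and $(A,z')$ lie in $(A\cup A',z)$. Since $U\in\Z_0$, a random point of any of these four lies in $U$ exactly when $z$ does, except with probability $o(1)$ as $\delta\to0$. Condition on $z\in U$. By Lemma~\ref{lem:stable}, on each of the four subcubes the expected squared distance from $\psi$ to its nearest polynomial is $O(\eta)$. The same holds for the distance from $\psi$ to $p_{A\cup A',z}$ on each of the three smaller ones. For small $\eta$ and $\delta$, Markov's inequality and Lemma~\ref{lem:small} give, with conditional probability at least $0.999$,
\begin{equation}\label{eq:agree}
\|\tau(A,z)-\tau(A',z)\|\le1\qquad\text{and}\qquad\|\tau(A,z)-\tau(A,z')\|\le1 .
\end{equation}
The first norm is over the $k$-subsets of $A\cap A'$. Fix such a $\delta$.

Call a subcube $(A,z)$ \emph{accurate} if at least half of it lies in $U$ and $\psi$ is within squared distance $O(\eta)$ of $p_{A,z}$ on it. Call the pair $(A,z)$ \emph{good} if, in addition, the first inequality in \eqref{eq:agree} holds with probability at least $0.9$ over $A'$. With a suitable implied constant, the conditional probability of being good is at least $0.9$. So with positive probability $(A,z)$ and $(A,z')$ are both good and the second inequality holds.

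\emph{Step 2: a distant base point.} Let $K(\tau,\tau')=\prod_i\frac13\big(2+\cos2\pi(\tau_i-\tau'_i)\big)$, where $i$ runs over all circle coordinates. Then $-\log K\asymp\|\tau-\tau'\|^2$. Also $K(\tau,\tau')=\E_\theta[\kappa_\tau(\theta)\kappa_{\tau'}(\theta)]$ for uniform $\theta$, where
\[
\kappa_\tau(\theta)=\prod_i\sqrt{2/3}\,\big(1+\cos2\pi(\theta_i-\tau_i)\big)\ge0 .
\]
Put $v(z)=1_{\rm good}(A,z)\,\kappa_{\tau(A,z)}(\theta)$. Hypercontractivity and H\"older's inequality give, for some $\lambda=\lambda(\delta)>0$,
\[
\E_{A,\theta}\langle v,N_{1-\delta}v\rangle\le\big(\E\|v\|_1^2\big)^\lambda\big(\E\|v\|_2^2\big)^{1-\lambda}\le\big(\E\|v\|_1^2\big)^\lambda .
\]
The left side is positive by Step 1. Since $v\ge0$, the quantity $\E\|v\|_1^2$ is the same average of $K$ over two \emph{independent} base points. So there are an internal point $z_*$ and a finite $R$ such that, with positive probability over $(A,z)$, both $(A,z)$ and $(A,z_*)$ are good and $\|\tau(A,z)-\tau(A,z_*)\|\le R$.

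\emph{Step 3: global coefficients.} For each $k$-set $e$, let $c_e\in T$ be the center of a smallest ball that contains $\tau(A',z_*)_e$ with probability at least $0.6$, given $e\subseteq A'$. Let $(A,z_*)$ be good. Let $\mathcal E$ be the event, of probability at least $0.9$ over $A'$, that the first inequality in \eqref{eq:agree} holds at $z_*$.

Take a maximal family of disjoint $k$-sets $e$ with $\Pr[\mathcal E\mid e\subseteq A']<0.8$. The corresponding events $e\subseteq A'$ are independent, so by Bessel's inequality the family has $O(\delta^{-k})$ members. Let $I$ be its union. For $e\subseteq A$ put
\[
w_e=\E\big[1_{\mathcal E}\,|\tau(A,z_*)_e-\tau(A',z_*)_e|^2\ \big|\ e\subseteq A'\big],
\]
so that $\sum_ew_e\le\delta^{-k}$. If $e\subseteq A\setminus I$, the ball of radius $\sqrt{5w_e}$ about $\tau(A,z_*)_e$ has conditional mass at least $0.6$. It therefore meets the ball defining $c_e$, whose radius is no larger. Thus $\sum_{e\subseteq A\setminus I}|c_e-\tau(A,z_*)_e|^2\le20\delta^{-k}$.

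Let $p=\sum_ec_e\prod_{i\in e}x_i$. We have found an internal set $\mathcal H$ of accurate subcubes, of positive probability, with the following property. On each of them, the degree-$k$ coefficients of $p_{A,z}-p$ have uniformly bounded $\ell^2$ norm, once we discard those that meet a uniformly bounded set $I$ of coordinates.

\emph{Step 4: lowering the degree.} Sample a subcube of density $\delta$, and inside it a $k$-dimensional cube with all weights $\delta'\to0$. Suppose that the subcube is in $\mathcal H$. With probability $1-o(1)$ the blocks avoid $I$. In that case $\Delta(p_{A,z}-p)$ is a sum of the degree-$k$ coefficients indexed by transversals of the blocks, with orthogonal random signs. Its mean square tends to $0$. Hence
\[
\E\big[1_{\mathcal H}1_U(x)\,|\Delta(\psi-p)|^2\big]\le O(\eta)\Pr[\mathcal H]+o(1).
\]
Given $x$, Fact~\ref{fact:wit} shows that $A$ and the small blocks are asymptotically uncorrelated. So we may replace $1_{\mathcal H}$ on the left by $w(x)=\Pr[\mathcal H\mid x]$. Now $w\in\Z_0$ by Lemma~\ref{lem:box}, since $1_{\mathcal H}$ ignores $x|_A$. In the limit, $\E[w1_U\df_{k-1}(\psi-p)]\le O(\eta)\Pr[\mathcal H]$. Since $\E[w1_U]\ge\Pr[\mathcal H]/2$, the claim follows.
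\end{proof}

\begin{lemma}\label{lem:nilglobal}
For every $k$-step nilspace $X$ of finite rank and every $\eps>0$, there is an $\eta>0$ as follows. Suppose that the local law of $\varphi:\Omega\to X$ satisfies $\int d(c,\Cu^{k+1}(X))\,d\mu_s^{k+1}(c)\le\eta$ on a set $U\in\Z_0$ of positive measure. Then some nil-map $P$ into $X$ satisfies $\E[d(\varphi,P)\mid\Z_0]\le\eps$ on a subset of $U$ of positive measure.
\end{lemma}
\begin{proof}
Induct on $k$, the case $k=0$ being trivial. The map $\pi\circ\varphi$ satisfies the hypothesis for $\bar X$, with an error that tends to $0$ with $\eta$. So on a set $U_1\subseteq U$ of positive measure in $\Z_0$, it is as close as we wish, conditionally on $\Z_0$, to a nil-map $\bar P$. Lift $\bar P$ to a nil-map $\tilde P$ into $X$ by Theorem~\ref{thm:nil}. Let $\psi(x)\in T$ minimize $d(\varphi(x),\tilde P(x)+\psi(x))$.

Two $(k+1)$-cubes with the same image under $\pi$ differ by a map with zero alternating sum. By compactness, this remains approximately true for a cube and a near-cube whose images are close. Hence $\df_k(\psi)$ and $\E[d(\varphi,\tilde P+\psi)\mid\Z_0]$ are as small as we wish on $U_1$. Apply Lemma~\ref{lem:global} to $\psi$ and take $P=\tilde P+p$.
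\end{proof}

\subsection{Proof of Theorem~\ref{thm:inverse}}

\begin{lemma}\label{lem:coupling}
Suppose that the local law of $\Xi$ is almost surely a cubic coupling. If $h\in\Z_k$ is a continuous real function of $\Xi$, then $h\in\N_k$.
\end{lemma}
\begin{proof}
Put $r(s,\cdot)=h-\E_{\mu_s^0}[h\mid\mathcal F_k]$. This has a jointly measurable version, because $\mathcal F_k$ is generated by countably many Radon--Nikodym derivatives of measures that depend measurably on $s$. By the definition of $\mathcal F_k$, we have $\int\prod_ar(s,\xi_a)\,d\mu_s^{k+1}=0$. So the box norms of the function $r(s,\Xi)$ on $\Omega$ tend to $0$ as $\delta\to0$. By the monotonicity in Lemma~\ref{lem:limit} they vanish for small $\delta$, and so $r\perp\Z_k$. Hence $\E r^2=\E[rh]=0$. That is, $h$ is $\mathcal F_k$-measurable for almost every $s$.

Suppose that $\E[|h-\E[h\mid\N_k]|^2\mid\Z_0]>c>0$ on a set $U_0$ of positive measure. Choose a typical value $s_0$ of $s$ on $U_0$, such that every weak neighborhood of $s_0$ is attained with positive probability on $U_0$. Theorems~\ref{thm:cs} and~\ref{thm:nil} give a nilspace $X$ of finite rank, a map $\gamma:\X\to X$ that takes $\mu_{s_0}^{k+1}$-almost every array to a cube, and a continuous $W$ with $\int|h-W(\gamma)|^2d\mu^0_{s_0}<c/9$.

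Choose $\eps$ so small that two $X$-valued maps at mean distance at most $\eps$ have $W$-values at mean square distance less than $c/9$. Let $\eta$ be given by Lemma~\ref{lem:nilglobal}. Approximate $\gamma$ by a simple function $\varphi$ whose discontinuities are $\mu^0_{s_0}$-null. We can arrange that, at $s=s_0$,
\[
\int|h-W(\varphi)|^2d\mu_s^0<c/9\qquad\text{and}\qquad\int d\big((\varphi(\xi_a))_a,\Cu^{k+1}(X)\big)\,d\mu_s^{k+1}<\eta .
\]
Both integrals are continuous at $s_0$, so the inequalities hold on a subset of $U_0$ of positive measure. Lemma~\ref{lem:nilglobal} now gives a nil-map $P$ with $\E[|h-W(P)|^2\mid\Z_0]<c$ on a further such subset. This contradicts the definition of $U_0$.
\end{proof}

\begin{lemma}\label{lem:reserved}
Let $h\in\Z_k$ be bounded and real. Almost surely, its restriction to a random subcube of density $\beta\in(0,1)$ is $\N_k$-measurable on that subcube.
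\end{lemma}
\begin{proof}
Among the fixed coordinates choose disjoint random sets $t_1,t_2,\dots$, where $t_j$ has density $(1-\beta)2^{-j}$. On the subcube define $\Xi(x)=(h(x\oplus t_\alpha))_\alpha$, where $\alpha$ ranges over the finite subsets of $\mathbb N$ and $t_\alpha=\bigcup_{j\in\alpha}t_j$. By Lemmas~\ref{lem:restrict} and~\ref{lem:coupling}, it suffices to check that the local law of $\Xi$ almost surely satisfies axiom (3).

Let $F$ be a monomial in the entries on the face $\{a_m=0\}$, involving only $t_1,\dots,t_r$. For $j>r$, let $F_j$ be obtained by using $t_j$ in place of direction $m-1$. Then $F_j$ is a function of the entries on $\{a_{m-1}=a_m=0\}$. Let $F'_j$ be obtained by using instead a new direction $m+j$ of a larger cube. Put
\[
\bar F_J=\frac1J\sum_{J<j\le2J}F_j,\qquad\bar F_J'=\frac1J\sum_{J<j\le2J}F'_j .
\]
Average over the subcube and the sets $t_j$. The expectations of $F_iF_j$, $F_iF'_j$ and $F'_iF'_j$, for distinct directions, are all values of one form $\Lambda_\delta$. In this form the weights of $t_1,\dots,t_r$ are fixed, and all other weights tend to $0$ as $J\to\infty$. By Lemma~\ref{lem:limit} they have a common limit. Hence $\E\int|\bar F_J-\bar F'_J|^2d\mu_s^{m+2J}\to0$. Along a subsequence, the integral tends to $0$ almost surely.

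By axiom (1), $\int FG\,d\mu_s=\int\bar F'_JG\,d\mu_s$ for every bounded function $G$ of the face $\{a_{m-1}=0\}$. So the conditional expectation of $F$ given that face is an $L^2$ limit of the $\bar F_J$, and is a function of the intersection of the two faces. There are countably many monomials $F$, so axiom (3) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
It suffices to show that a bounded real $h\in\Z_k$ with $h\perp\N_k$ is zero. Let $\delta<1/(k+1)$. In the expression for $\|h\|_\delta^{2^{k+1}}$, condition on the blocks and on $y$. Each factor $h(x^a)$ with $a\ne0$ is the restriction of $h$ to a random subcube, composed with the map that forgets the fixed coordinates. This map is a projection. Composition with it preserves both nil-maps and $\Z_0$-measurability. By Lemma~\ref{lem:reserved}, the product of these factors is almost surely in $\N_k$. Thus $\|h\|_\delta=0$, and Lemma~\ref{lem:box} gives $h=0$.
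\end{proof}

\section{Roadmap for proving Theorems~\ref{thm:main} and~\ref{thm:char}}

We first collect the features that are relevant to a given function.

\begin{definition}
A \emph{feature system} on $\Omega$ is a tuple $\xi$ consisting of finitely many internal Boolean functions, a frame $\bu$, and a $k$-step nil-map $P_k$ for each $k\ge1$, with the following property. For every $k\geq0$ and every bounded function $h$ of $\xi$, the function $\E[h\mid\Z_k]$ is a function of $\xi_k:=(\bu,P_1,\dots,P_k)$.
\end{definition}

Compactifying the real coordinates, we view $\xi$ as an internal map into a compact metric space. Any tuple of this shape can be enlarged to a feature system, by extending the frame and replacing each $P_k$ by a pair $(P_k,P_k^+)$. Indeed, Theorem~\ref{thm:inverse} and Lemma~\ref{lem:frames}(a) let us add generators for $\E[F\mid\Z_k]$, for all $k$ and a countable dense set of continuous functions $F$ of the tuple. We then repeat this countably many times.

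Let $m_\nu\to\infty$, and let $\Omega'$ be the ultraproduct of the $Q_{m_\nu}$. An internal projection $M:\Omega'\to\Omega$ is \emph{faithful} for $\xi$ if $\xi\circ M$ and $\xi$ have the same law on every cube with rational weights.

\begin{lemma}\label{lem:faithful}
Let $\xi$ be a feature system. There are sets $\mathcal M_\nu$, of probability tending to $1$ under a random projection, such that every choice of $M_\nu\in\mathcal M_\nu$ is faithful. If $M$ is faithful, then $\bu\circ M$ is a frame, and for every bounded Borel $h$ the function $\E[h(\xi\circ M)\mid\Z_k]$ is obtained from $\E[h(\xi)\mid\Z_k]$ by substituting $\xi_k\circ M$ for $\xi_k$.
\end{lemma}
\begin{proof}
Fix the weights $\delta$ and bounded continuous functions $f_a$ of $\xi$. For a fixed cube $c$ in $Q_m$ and a random $M$, the image $M\circ c$ is a $\hat\delta$-cube in $Q_n$, where $\hat\delta_j$ is the size of the $j$th block of $c$ divided by $m+1$. For a random $\delta$-cube $c$, we have $\hat\delta\to\delta$ in probability. By \eqref{eq:face}, $\Lambda$ is Lipschitz near $\delta$, uniformly in $n$. So $\E_M\Lambda_\delta(f\circ M)-\Lambda_\delta(f)\to0$.

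For two independent cubes $c,c'$, the law of one coordinate of $(M\circ c,M\circ c')$ tends in probability to the product law. By Fact~\ref{fact:wit}, the variance of $\Lambda_\delta(f\circ M)$ tends to $0$. Countably many such conditions imply faithfulness. Markov's inequality, applied to a geometrically weighted sum of their truncated errors, gives the sets $\mathcal M_\nu$.

If $M$ is faithful, then $\bu\circ M$ is a frame by Lemma~\ref{lem:frames}(c), and each $P_k\circ M$ is a nil-map. So functions of $\xi_k\circ M$ are in $\Z_k$. Box norms of functions of $\xi$ with rational $\delta$ are preserved, and hence so is orthogonality to $\Z_k$.
\end{proof}

Everything now reduces to the following theorem, which does not mention the property being tested.

\begin{theorem}\label{thm:lift}
Let $\xi$ be a feature system on $\Omega$ containing the Boolean function $f$. Let $M$ be faithful for $\xi$, and let $g$ be an internal Boolean function on $\Omega'$. Then there are functions $\tilde g_\nu$ on $Q_{n_\nu}$, each obtained from some $g_{\nu'}$ by an injective projection, such that
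\[
\lim\dist(f_\nu,\tilde g_\nu)\le\lim\dist(f_\nu\circ M_\nu,g_\nu).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\C_n$ is nonempty for the upper bound. Let $g\in\C_n$ be nearest to $f$. Since $n\ge m^2$, the projection $M$ is injective with probability $1-o(1)$ as $m\to\infty$, and then $g\circ M\in\C$. The random variable $\dist(f\circ M,g\circ M)$ has mean $\dist(f,g)$. Its variance is at most $\E_{a,b}|\rho(a,b)|\le(m+1)^{-1/2}$. So $\dist(f\circ M,\C)\le\dist(f,\C)+\eps$ with probability $1-o(1)$.

Suppose that the other bound fails. Then there are $m_\nu\to\infty$, $n_\nu\ge m_\nu^2$ and $f_\nu$ such that $\dist(f_\nu\circ M,\C)<\dist(f_\nu,\C)-\eps$ with probability at least $\eps/2$. Take a feature system containing $f$. By Lemma~\ref{lem:faithful}, we may choose a faithful $M$ within these events. Let $g_\nu\in\C$ be nearest to $f_\nu\circ M_\nu$. The functions $\tilde g_\nu$ of Theorem~\ref{thm:lift} are in $\C$, and $\lim\dist(f_\nu,\tilde g_\nu)\le\lim\dist(f_\nu,\C)-\eps$. This is absurd.
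\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:test} and Theorem~\ref{thm:char}]
Take $m$ large. If $n<m^2$, read all of $f$. Otherwise read $f\circ M$. The estimator outputs $\dist(f\circ M,\C)$. The one-sided tester rejects exactly when $M$ is injective and $f\circ M\notin\C$.

If $\mathcal P$ is semi-hereditary with witness $\C$, the one-sided tester for $\C$ at distance $\eps/2$ tests $\mathcal P$ for large $n$. Conditioning on injectivity makes it oblivious. Conversely, suppose that $\mathcal P$ has an oblivious one-sided tester, and let $\C$ consist of the injective projections of its members. Any view of $f\in\C_n$ is also a possible view of a member of $\mathcal P$ with at least $n$ variables. So for large $n$ the tester always accepts $f$, and $\dist(f,\mathcal P)<\eps$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lift}}

Enlarge $(\xi\circ M,g)$ to a feature system $\xi'$ on $\Omega'$. Its frame extends $\bu\circ M$, and its nil-maps are $P'_k=(P_k\circ M,P_k^+)$. For a finite $n$, let $\lambda_n$ be the law of the array $(\xi'(x^a))_{a\in Q_n}$, on the cube in $\Omega'$ with all weights $1/(n+1)$.

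Call a random array on $Q_n$ \emph{admissible} if its law is absolutely continuous with respect to $\lambda_n$. Almost surely, the $g$-entries of an admissible array are an injective projection of some $g_{\nu'}$, and its $P'_k$-entries form a cube. An admissible array of some of the features extends to one of all the features, by sampling from the conditional law under $\lambda_n$.

We prove the following statement by induction on $k$. Throughout, $x$ is uniform in $Q_{n_\nu}$ and independent of the arrays.

\begin{quote}
$(\mathrm H_k)$ For every Borel map $\Theta$ from the values of $\xi'_k$ into a compact metric space, there are admissible arrays $Y_\nu$ on $Q_{n_\nu}$ such that $(\xi_\nu(x),\Theta(Y_\nu(x)))$ converges in law to $(\xi\circ M,\Theta(\xi'))$.
\end{quote}

By diagonalization, it suffices to arrange that
\begin{equation}\label{eq:goal}
\big|\lim\E[F(\xi_\nu(x))\,\Theta(Y_\nu(x))]-\E[F(\xi\circ M)\,\Theta(\xi')]\big|\le\eps
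\end{equation}
for finitely many pairs $(F,\Theta)$, with $F$ continuous, $\Theta$ real and Borel, and both bounded by $1$. We describe the choices for one pair. They can all be made for finitely many pairs at once.

\subsection{Matching the frame}

By Lemma~\ref{lem:frames}(b), the members of the frame are independent under $\lambda_n$. A bit is a uniformly random literal or constant on $Q_n$. A regular element of degree $d$ is a Gaussian polynomial with covariance $\rho(a,b)^d$. Expanding this covariance shows that its Fourier coefficients of degree at most $d$ are independent and non-degenerate, and that the others vanish. Its value at each point is a standard Gaussian.

Fix a finite subfamily $\bu_J$ of $\bu$ and $\rho<1$. Sample the frame entries from $\lambda_{n_\nu}$, and then modify those corresponding to $\bu_J\circ M$ as follows. For a bit $u$, replace the array by the function $u_\nu$ on $Q_{n_\nu}$. For a regular $u$, replace the Gaussian array $G$ by $\rho u_\nu+\sqrt{1-\rho^2}\,G$. By the preceding description, the result $Y_\nu$ is admissible.

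We have $\E_Y\Theta(Y_\nu(x))=\Psi(\bu_{J,\nu}(x))$, where $\Psi$ is a Gaussian convolution of $\E[\Theta\mid\bu_J\circ M]$. So $\Psi$ is bounded and continuous, and the first expectation in \eqref{eq:goal} tends to $\E[F(\xi\circ M)\Psi(\bu_J\circ M)]$. As $\rho\to1$ and then $J$ increases, $\Psi(\bu_J\circ M)\to\E[\Theta\mid\bu\circ M]$ in $L^2$. By Lemma~\ref{lem:faithful}, $\E[F(\xi\circ M)\mid\Z_0]$ is a function of $\bu\circ M$. So the limit is $\E[F(\xi\circ M)\Theta]$. This proves $(\mathrm H_0)$.

\subsection{Matching the nil-maps}

Let $k\ge1$, and abbreviate $P=P_k$, $P'=P'_k$ and $L=\xi'_{k-1}$. The maps $P$ and $P'$ take values in nilspaces $X$ and $X'=X\times X^+$. Let $T$ and $T'=T\times T^+$ be the groups given by Theorem~\ref{thm:nil}. Every $\Z_{k-1}$-measurable function of $\xi'$ is a function of $L$. In particular, so is $\pi\circ P'$.

\begin{lemma}\label{lem:coset}
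There is a closed subgroup $\Gamma'\le T'$ such that $P'\bmod\Gamma'$ is a function of $L$ and the following holds for every $n$. Under $\lambda_n$, given the array of $L$, the array of $P'$ is Haar-distributed on a coset of the $\Gamma'$-valued polynomials of degree at most $k$.
\end{lemma}
\begin{proof}
A Borel section of $\pi$ gives a Borel map $\theta:X'\to T'$ with $\theta(y+t)=\theta(y)+t$. For a character $\chi$ of $T'$, put $\phi_\chi=\chi(\theta(P'))$. We claim that $\phi=\phi_\chi$ is either $\Z_{k-1}$-measurable or orthogonal to $\Z_{k-1}$.

Split the coordinates at random into two halves, and write points as $(w,y)$. For any $y,y'$, the function $w\mapsto\phi(w,y')\bar\phi(w,y)$ has order $k-1$. To see this, form a $(k+1)$-cube by setting $k$ blocks of $w$ to zero and by changing $y$ to $y'$. By Theorem~\ref{thm:nil}, the alternating sum of $\theta(P')$ on this cube is a Borel function of the values of $\pi\circ P'$. Those values are $\B_\delta$-measurable, as are the factors at which some block is zeroed.

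Let $\phi_0=\E[\phi\mid\Z_{k-1}]$ and $v=\phi_0\bar\phi$. For independent uniform $y,y'$, Lemma~\ref{lem:restrict} gives
\[
0=\E\big[(\phi-\phi_0)(w,y)\;\bar\phi_0(w,y')\;\phi(w,y')\bar\phi(w,y)\big]=\E\big[(1-v(w,y))\,\bar v(w,y')\big].
\]
So $\langle v,N_{1/2}v\rangle=\E\bar v=\|\phi_0\|_2^2=\|v\|_2^2$. Hence $v$ is a constant with $\bar v=|v|^2$, so it is $0$ or $1$. This proves the claim.

The characters with $\phi_\chi\in\Z_{k-1}$ form a group. Let $\Gamma'$ be its annihilator. Then $P'\bmod\Gamma'$ is a function of $L$, so the array of $P'$ lies in a single coset, given the array of $L$. It remains to prove that the joint law is invariant under adding a $\Gamma'$-valued polynomial $q$ of degree at most $k$.

A cube in $X'$ is determined by its values at the vertices with $|a|\le k$. So it suffices to consider the test functions $\prod_{|a|\le k}\phi_{\chi_a}(x^a)\prod_bg_b(x^b)$, with $g_b$ bounded functions of $L$. Adding $q$ multiplies such a function by $\prod_a\chi_a(q(a))$. This factor is $1$ if every $\chi_a$ annihilates $\Gamma'$. Otherwise, take a maximal $a$ for which $\chi_a$ does not. By the claim and Lemma~\ref{lem:vn} at order $k-1$, the test function has mean zero.
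\end{proof}

We now deduce $(\mathrm H_k)$ from $(\mathrm H_{k-1})$. Write $\Theta=\Theta(L,P')$. Let $\Gamma$ be the image of $\Gamma'$ in $T$, and let $\Gamma_0$ be the kernel of $\Gamma'\to\Gamma$.

\paragraph{The target law.} By Lemma~\ref{lem:coset}, the law of $(L,P')$ is $\Gamma'$-invariant. By Lemma~\ref{lem:faithful}, for any bounded $F$, the function $\tilde F=\E[F(\xi\circ M)\mid\Z_k]$ depends only on $(L,P\circ M)$. So it is $\Gamma_0$-invariant. It follows that the law of $(\xi\circ M,L,P')$ is $\Gamma_0$-invariant. Also, $P\circ M$ and $P'\bmod\Gamma'$ together determine $P'$ up to $\Gamma_0$. Therefore:
\begin{equation}\label{eq:target}
\parbox{0.85\linewidth}{given $(\xi\circ M,L)$, the point $P'$ is Haar-distributed on the unique $\Gamma_0$-orbit that has $X$-component $P\circ M$ and the prescribed value modulo $\Gamma'$.}
\end{equation}

\paragraph{Smoothing the test function.} Let $V$ be a symmetric open neighborhood of $0$ in $\Gamma$. Let $V'$ be its preimage in $\Gamma'$, with Haar measure $|V'|$. Write $\Theta^V$ for the average of $\Theta$ over translations of $P'$ by $V'$. Then $\E[F(\xi\circ M)\Theta^V]=\E[\tilde F^V\Theta]$. By continuity of translation in $L^1$, this tends to $\E[F(\xi\circ M)\Theta]$ as $V$ shrinks. Fix $V$ so that the difference is at most $\eps/2$.

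Next choose a continuous $\Theta_0(L,P')$ such that $e(L)=\E[|\Theta-\Theta_0|\mid L]$ has mean at most $\eps|V'|/4$. The function $\Theta_0^V$ is continuous. By Lemma~\ref{lem:coset},
\begin{equation}\label{eq:smooth}
|\Theta^V-\Theta_0^V|\le e(L)/|V'|
\end{equation}
almost surely. So the same inequality holds at every entry of an admissible array.

\paragraph{Removing the discrepancy.} Apply $(\mathrm H_{k-1})$ to the map $(L,\ P'\bmod\Gamma',\ e)$. Let $L_\nu$ and $R_\nu$ be the $L$-entries and the $P'$-entries of the resulting arrays. Let $R^X_\nu$ be the $X$-component of $R_\nu$. Both $R_\nu^X$ and $P_\nu$ are cubes in $X$, and the distance between $R^X_\nu(x)$ and $P_\nu(x)$ in $X/\Gamma$ tends to $0$ in probability.

Let $\psi_\nu(x)\in\Gamma$ minimize $d(P_\nu(x),R^X_\nu(x)+\psi_\nu(x))$. As in Lemma~\ref{lem:nilglobal}, compactness shows that $\Delta\psi_\nu\to0$ in probability on $(k+1)$-cubes. By the remark after Lemma~\ref{lem:stable}, there are $\Gamma$-valued polynomials $q_\nu$ of degree at most $k$, depending on the arrays, such that $d(P_\nu,R^X_\nu+q_\nu)\to0$ in probability. Lift their coefficients to $\Gamma'$.

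Let $q'_\nu$ be an independent Haar-random $\Gamma'$-valued polynomial of degree at most $k$, conditioned on its image in $\Gamma$ being everywhere within $1/\nu$ of zero. This event has positive probability. Put $R'_\nu=R_\nu+q_\nu+q'_\nu$. By Lemma~\ref{lem:coset}, the array $(L_\nu,R'_\nu)$ is admissible.

The law of $R'_\nu(x)$, given $x$ and $L_\nu$, is $\Gamma_0$-invariant. Its value modulo $\Gamma'$ is that of $R_\nu(x)$, and its $X$-component approaches $P_\nu(x)$. By \eqref{eq:target}, the tuple $(\xi_\nu(x),L_\nu(x),R'_\nu(x))$ converges in law to $(\xi\circ M,L,P')$.

Finally, add to $R'_\nu$ an independent uniformly random constant from $V'$. The array remains admissible, and the effect is to replace $\Theta$ by $\Theta^V$ in the first expectation of \eqref{eq:goal}. The corresponding expectations for the continuous function $\Theta_0^V$ converge. By \eqref{eq:smooth} and the convergence of $\E\,e(L_\nu(x))$, replacing $\Theta^V$ by $\Theta_0^V$ costs at most $\eps/4$ on each side. This proves \eqref{eq:goal}, and hence $(\mathrm H_k)$.

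\subsection{Choosing the values}

Let $W$ be the conditional law of the pair $(f\circ M,g)$ given $\bigvee_k\Z_k$. It is a random distribution on $\{0,1\}^2$, and by martingale convergence it is a function of $(\xi'_k)_{k\ge0}$. Lemma~\ref{lem:vn} and reflection invariance give two facts about $\lambda_n$.
\begin{enumerate}
\item[(i)] For a bounded function $h$ of $\xi'$, the conditional expectation of $h(x^a)$ given the whole array of $\xi'_k$ is $\E[h\mid\Z_k](x^a)$. (Use the vertex $\emptyset$.)
\item[(ii)] Given the arrays of all the $\xi'_k$, the pairs $(f\circ M,g)(x^a)$ are independent, with laws $W(x^a)$. (Use the vertex $[n]$ and let $k\to\infty$.)
\end{enumerate}

Put $W_k=\E[W\mid\Z_k]$ and $e_k=\E[\|W-W_k\|\mid\Z_k]$. Apply $(\mathrm H_k)$ to $(W_k,e_k)$, and resample all entries other than those of $\xi'_k$ from the conditional law. By (i), the mean of $\|W-W_k\|$ at $Y_\nu(x)$ tends to $\E e_k$. This tends to $0$ as $k\to\infty$. A diagonal choice therefore gives admissible arrays for which $(f_\nu(x),W(Y_\nu(x)))$ converges in law to $(f\circ M,W)$.

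Now resample the pair of Boolean entries independently at each $x\in Q_{n_\nu}$. Use the law $W(Y_\nu(x))$ conditioned on the first entry being $f_\nu(x)$, if this has positive probability. Otherwise use $W(Y_\nu(x))$ itself. By (ii), the array remains admissible. Let $\tilde g_\nu$ be its $g$-entries.

The probability that $\tilde g_\nu(x)\ne f_\nu(x)$ is a bounded function of $(f_\nu(x),W(Y_\nu(x)))$. This function is continuous wherever the conditioning event has positive probability, which holds almost surely under the limit law. Hence
\[
\lim\E\,\dist(f_\nu,\tilde g_\nu)=\Pr[f\circ M\ne g].
\]
Almost surely $\tilde g_\nu$ is an injective projection of some $g_{\nu'}$. Choosing such an outcome whose distance is at most the mean proves Theorem~\ref{thm:lift}. \qed

\appendix
\section{Stability of polynomials}\label{app:poly}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Induct on $k$ and $n$, the cases $k=0$ and $n=0$ being trivial. After flipping $x_n$ if necessary, write $p=p_0+x_nq$, where $\E|p_0|\le\E|p|$. Then $q$ has degree at most $k-1$ and $\E|q|\le2\E|p|$. If $c_k\le c_{k-1}/2$, both $p_0$ and $q$ lift by induction. This gives a lift $\tilde p$ with $\|\tilde p\|_2\le4\cdot3^k\,\E|p|$, which is at most $3^{-k}/4$ for small $c_k$. Now $|p|\ge|\tilde p|-2\tilde p^2$ pointwise, and $\|\tilde p\|_1\ge3^{-k}\|\tilde p\|_2$ by hypercontractivity. So $\E|p|\ge3^{-k}\|\tilde p\|_2/2$, as required.
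\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
It suffices to treat $T=\R/\mathbb Z$. Indeed, suppose that $\psi$ takes values in the subgroup of order $r$ and is close to a polynomial $p$. Then $rp$ is small, so it has a small real lift $\tilde p$, and $p-\tilde p/r$ takes values in the subgroup.

Let $d(\psi)$ be the $L^2$ distance from $\psi$ to the polynomials of degree at most $k$, and let $D(\psi)=\E|\Delta\psi|^2$. Constants depend only on $k$.

\emph{Small distances.} We show that there is an $\eps_0>0$ such that $d(\psi)^2=O(D(\psi))$ whenever $d(\psi)\le\eps_0$. Subtracting a nearest polynomial, assume that $\|\psi\|_2=d=d(\psi)$. Put $\theta=2^{-k-3}$, $E=\{|\psi|>\theta\}$ and $E'=\{|\psi|>2^{-k-2}\theta\}$. Then $\Pr[E']=O(d^2)$.

If $x\in E$ and no other vertex is in $E'$, then $|\Delta\psi|\ge\theta/2$. Two distinct vertices have correlation in $[0,1-\frac1{k+1}]$. So hypercontractivity gives $\Pr[E]=O(D+d^{2+c})$ for some $c>0$.

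Let $h$ be the real lift of $\psi$ to $[-\theta,\theta]$ off $E$, and $0$ on $E$. Then $\E|\Delta h|^2=O(D+\Pr[E])$. On the other hand, $\E|\Delta h|^2=\Omega(\|h^{>k}\|_2^2)$, because a set of size greater than $k$ meets every block in an odd number of points with probability bounded below. Comparing $\psi$ with $h^{\le k}$ gives $d^2=O(D+d^{2+c})$, which proves the claim.

\emph{Changing the weights.} Write $D_\delta$ for the analogue of $D$ with weights $\delta$. If every $\delta_j$ lies in $[\frac1{4k+4},\frac1{2k+2}]$, then $D_{\delta'}=O(D_\delta)$ for all $\delta'$. To see this, first split each block into $4k+4$ random pieces and telescope, so that we may assume $\delta_j'\le\delta_j$. Then enlarge the blocks $b_j$ to disjoint random sets of density $2\delta_j$. Let $b_j'$ be a uniformly random subset of the $j$th enlarged set. A flip of $b_j$ is a flip of $b_j'$ followed by a flip of $b_j'\oplus b_j$. This writes $\Delta\psi$ as a sum of $2^{k+1}$ alternating sums on $\delta$-cubes.

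\emph{A martingale.} Reduce a function of $m$ variables to one of $m-1$ variables as follows. Choose a uniform pair $\{i,j\}\subseteq\{0,\dots,m\}$ and a uniform $\sigma\in\{0,1\}$, and impose $x_j=x_i\oplus\sigma$, where $x_0=0$. Repeat until $k+1$ variables remain, and let $D^*(\psi)$ be the expected squared alternating sum of the final function. Then $D^*$ is a martingale along the process.

The resulting partition of $\{0,\dots,m\}$ has probability proportional to the product of the factorials of its class sizes~\cite{King}. This is the law of the blocks of a $\delta$-cube, with $(\delta_0,\dots,\delta_{k+1})$ drawn from the Dirichlet$(2,1,\dots,1)$ distribution, conditioned on $B_1,\dots,B_{k+1}$ being nonempty. For $m\ge k+1$ the conditioning event has probability bounded below, and off it the alternating sum is zero. By the preceding paragraph, $D^*\asymp D$.

\emph{No large jumps.} Choose $l$ with $2^{-l/2}\le\eps_0/2$, and put $\eps_1=4^{-l}\eps_0/2$. If $d(\psi)>\eps_0$, we claim that at most $2l^2$ pairs admit a move that leads to distance at most $\eps_1$. Otherwise these pairs contain a matching of size $l$ or a star with $l+1$ leaves. In either case we get $l$ such moves $x_{j_r}:=x_{i_r}\oplus\sigma_r$, in which the $j_r$ are distinct, nonzero, and different from all the $i_r$.

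The corresponding substitution operators $S_r$ commute. The function $\prod_r(I-S_r)\psi$ vanishes wherever one of the $l$ equations holds, hence outside a set of measure $2^{-l}$. Each term of its expansion other than $\psi$ is within $2^{l/2}\eps_1$ of a polynomial of degree at most $k$. So $d(\psi)\le2^{-l/2}+4^l\eps_1\le\eps_0$, a contradiction.

\emph{Conclusion.} Suppose that $d(\psi)>\eps_0$. A step from $m$ variables jumps from distance above $\eps_0$ to distance at most $\eps_1$ with probability $O(m^{-2})$. Choose $m_1\ge k+1$ so that these probabilities sum to at most $1/2$ over $m>m_1$. Stop the process when the distance is at most $\eps_0$, or when at most $m_1$ variables remain.

With probability at least $1/2$, the stopped function either has distance in $(\eps_1,\eps_0]$, or has distance above $\eps_0$ and at most $m_1$ variables. In the first case $D$ is bounded below by the estimate for small distances. In the second it is bounded below by compactness. Optional stopping gives $D(\psi)=\Omega(1)$. Together with the estimate for small distances, this proves the lemma.
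\end{proof}

\section{Proof of Lemma~\ref{lem:frames}}\label{app:frames}

(a) Let $V_d$ be the closed span of the products of bits and regular elements of total degree at most $d$. We show by induction that $V_d=H_0\oplus\dots\oplus H_d$. By induction and hypercontractivity, $V_d$ contains $H_0,\dots,H_{d-1}$ and all products of an element of $H_l$ with an element of $H_{d-l}$, for $0<l<d$.

Suppose that $u\in H_d$, with tensor $\tau$, is orthogonal to $V_d$. If $d=1$, then $u$ is orthogonal to all bits, so it is regular. If $d\ge2$, take the top singular vectors of a flattening of $\tau$. They are symmetric and vanish on diagonals, so they define elements $v\in H_l$ and $v'\in H_{d-l}$. The inner product $\langle u,vv'\rangle$ is $d!$ times the top singular value, so again $u$ is regular. In both cases $u\in V_d$, and so $u=0$.

Thus every $\Z_0$-measurable function depends on countably many bits and regular elements. The regular elements of each degree form a closed subspace, orthogonal to the bits. Two bits are either orthogonal or equal up to sign. So Gram--Schmidt gives the required extension.

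(b) Let $u_j\in H_{d_j}$ have tensor $\tau_j$, and let $a_j$ be vertices of the cube. The moment--cumulant formula gives
\begin{equation}\label{eq:diagram}
\E\prod_ju_j(x^{a_j})=\sum_\Pi\tau_\Pi\prod_{b\in\Pi}\kappa_b .
\end{equation}
Here $\Pi$ ranges over the partitions of the index slots of the tensors into classes of size at least two, each containing at most one slot of any tensor. The number $\kappa_b$ is the joint cumulant of the variables $\chi_1(x^{a_j})$ for the tensors meeting $b$. The number $\tau_\Pi$ is obtained by assigning one index to each class and summing $\prod_j\tau_j$. Repeated Cauchy--Schwarz bounds any such sum by the product of the Euclidean norms of the tensors.

Suppose that all the $u_j$ are regular. If a class has size at least three, fix its index $i$ first and apply this bound to the rest. We gain a factor $\max_i\|\tau_j(i,\cdot)\|$, which tends to $0$. If all classes are pairs and $\tau_j$ shares $l$ of them with another tensor, where $0<l<d_j$, contract these two tensors first. We gain the operator norm of a flattening of $\tau_j$, which also tends to $0$. The surviving partitions match whole tensors in pairs. They give Wick's formula with covariances $\rho(a_i,a_j)^{d}\langle u_i,u_j\rangle$. Gaussian laws are determined by their moments, so the joint law is as claimed.

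Finally, deleting the monomials that contain any of finitely many given coordinates does not change a regular element of $H_d$. This proves independence from the bits.

(c) By hypercontractivity, a polynomial of bounded degree with a finite limit law has bounded norm, and its moments are those of that law. The two-point correlations therefore identify the degrees and show orthonormality.

Every fully supported rational distribution on $\{-1,1\}^4$ that is invariant under negation arises as the law of one coordinate at four vertices of a cube with rational weights. So the six pair cumulants and the fourth cumulant $\kappa_{1234}$ range over a dense subset of a neighborhood of $0$. The laws of $u$ thus determine the coefficients of \eqref{eq:diagram}, with $u_1=\dots=u_4=u$, as a polynomial in these seven variables.

For $0<l<d$, the coefficient of $(\kappa_{12}\kappa_{34})^l(\kappa_{23}\kappa_{14})^{d-l}$ is a positive multiple of $\mathrm{tr}\big((SS^{\mathsf T})^2\big)$, where $S$ is the corresponding flattening. It vanishes exactly when $\|S\|\to0$. For $d=1$, the coefficient of $\kappa_{1234}$ is $\sum_i\tau(i)^4$. For a unit vector, this is $0$ exactly when $u$ is regular, and $1$ exactly when $u$ is a bit. \qed

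\end{document}
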